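# Multiplicity one in metaplectic geometric Langlands

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a semisimple group, $X$ a curve of genus at least two, and $q$ a metaplectic parameter with dual group $H$. We show that, over the irreducible twisted $H$-local systems, twisted D-modules on $\mathrm{Bun}_G$ are modules over a vector bundle of semisimple algebras. When $H$ is simply connected, under a mild further hypothesis, this is an Azumaya algebra. Every irreducible twisted local system is then the eigenvalue of exactly one irreducible Hecke eigensheaf. The proof uses neither Whittaker models nor opers.

## 1. Introduction

A **spectral action** spreads an automorphic category over a moduli space of $L$-parameters. It does not say what lies over a given parameter. That is the problem of existence and uniqueness of **Hecke eigensheaves**, whose solution completed the proof of the geometric Langlands conjecture [GR24].

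In the **metaplectic theory** of Gaitsgory and Lysenko [GL18], the Betti spectral action was constructed by Park [Par26]. This article determines the fibers of the metaplectic automorphic category at irreducible parameters.

Let $X$ be a smooth projective connected curve of genus $g$ over an algebraically closed field $k$ of characteristic zero. Let $q$ be a metaplectic parameter for $G$, with dual data $(H,\mathcal G_Z)$. Write $\mathcal C$ for the category of $q$-twisted D-modules on $\mathrm{Bun}_G$, and $\mathrm{Loc}$ for the stack of $\mathcal G_Z$-twisted de Rham $H$-local systems. Let $S\subset\mathrm{Loc}$ be the irreducible locus. We will construct an action of $\mathrm{QC}(\mathrm{Loc})$ on $\mathcal C$, and we put $\mathcal C^{\rm irr}=\mathcal C\otimes_{\mathrm{QC}(\mathrm{Loc})}\mathrm{QC}(S)$.

**Theorem 1.0.1.** *Let $G$ be semisimple and $g\ge2$.*

*(a) There is a vector bundle of algebras $\mathcal A$ on $S$, with semisimple fibers, and a $\mathrm{QC}(S)$-linear equivalence $\mathcal C^{\rm irr}\simeq\mathcal A\text{-mod}$.*

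*(b) Assume:*

$(*)$ *$H$ is simply connected; $Z_H$ is cyclic or $G$ is adjoint; and if $g=2$, then $G$ has no factor of type $A_1$.*

*Then $\mathcal A$ is an Azumaya algebra of positive rank.*

**Corollary 1.0.2.** *Assume $(*)$, and let $\sigma\in S(k)$. The category of Hecke eigensheaves with eigenvalue $\sigma$ is equivalent to $\mathrm{Vect}$. Its generator $\mathcal F_\sigma$ is a semisimple regular holonomic D-module, which is cuspidal and has nilpotent singular support.*

*For $k=\mathbb C$, it gives a perverse eigensheaf in the Betti category $\mathcal A^q_G$ of [Par26]. Every constructible Betti eigensheaf for $\sigma$ is a sum of its shifts.*

Subject to the exclusion in genus two, $(*)$ holds in the following cases:

- every cover of $G_2$, $F_4$ or $E_8$;
- the metaplectic double cover of $\mathrm{Sp}_{2n}$;
- covers of $\mathrm{SL}_n$ whose quadratic form has order divisible by $n$;
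- covers of an adjoint group of degree prime to the order of the Weyl group.

The last case includes the trivial cover. There we obtain a new proof of the existence and uniqueness of eigensheaves in [GR24].

### 1.1. Earlier work

The case of a torus is due to Lysenko [Lys13]. Bogdanova proved the non-vanishing of twisted Whittaker coefficients [Bog25] and constructed the quantum Betti Langlands functor [Bog26]. The quantum Langlands equivalence is proved in [OAI26] at irrational level, whereas metaplectic parameters correspond to rational levels. On the quantum group side, Ganev, Jordan and Safronov [GJS19] found Azumaya algebras at roots of unity. Theorem 1.0.1 is an automorphic counterpart of their result.

The untwisted proof does not carry over. It relies on opers, which arise at the critical level, and on uniqueness of Whittaker models, which fails for covers.

### 1.2. Outline of the proof

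**1.2.1. The de Rham spectral action.** The final count needs the de Rham setting, where $\mathrm{Loc}$ has few functions. So Sect. 3 first proves the vanishing conjecture of [GL18]. We combine the induction to the cuspidal case from [Gai04] with Deligne's use of Schur functors [Del02].

**1.2.2. Purity.** The skyscraper sheaf at an irreducible local system turns out to be a *direct summand* of a finite composition of Hecke functors (Sect. 4). This is suggested by the averaging functors of [FGV02]. Projection to an eigenvalue therefore obeys the decomposition theorem. Together with Drinfeld's compactification of the diagonal, this gives semisimplicity (Sect. 5).

**1.2.3. Counting.** As in [GR24], we finish with simple connectivity of $S$, a Hartogs argument and a dimension count (Sect. 6). In place of the endomorphisms of the Poincaré sheaf, we count top-dimensional components of the inertia stack of $\mathrm{Bun}_G$.

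### 1.3. Scope

We do not describe $\mathcal C$ over the reducible locus, and we do not compute the rank or the Brauer class of $\mathcal A$. Without $(*)$ we prove only part (a).

The results quoted in Sect. 2.4.1 and Theorem 5.1.1 were published for untwisted sheaves. In both places we explain why the proofs apply to twisted ones.

## 2. Preliminaries

Until Sect. 4, $G$ is reductive and $g$ is arbitrary unless we say otherwise.

### 2.1. Conventions

Put $Y=\mathrm{Bun}_G$ and $d=\dim Y$. The symbol $\mathrm{Hom}$ denotes a complex, and $\mathrm{Hom}^0$ its zeroth cohomology. *Perverse* means lying in the heart of the usual $t$-structure on D-modules. A *chart* is a smooth map from an affine scheme, together with a trivialization of the gerbe.

All constructions commute with extension of $k$. We use our results over larger algebraically closed fields as well.

The parameter $q$ gives a quadratic form $Q$ on the coweight lattice $\Lambda$. Its bilinear form $b$ satisfies $b(\alpha,\lambda)=\langle\check\alpha,\lambda\rangle Q(\alpha)$ for coroots $\alpha$. The weight lattice of $H$ is $\Lambda^\sharp=\ker b$, and its roots are the $\mathrm{ord}(Q(\alpha))\,\alpha$. Each simple factor of $H$ thus has the type of a factor of $G$ or the dual type. In particular $\dim H=\dim G$, and if $H$ is simply connected, then

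$$|Z_H|=|\pi_1(G)|\cdot|Z_G|.\tag{2.1}$$

### 2.2. The Hecke action

We recall the following from [GL18, Sects. 8–9] and [AGK+20, Sect. 11].

Let $\mathbf R$ be the Ran category of the $\mathcal G_Z$-twist of $\mathrm{Rep}(H)$. A symmetric monoidal functor $\mathbf R\to\mathbf B$ is the same as a $\mathrm{Dmod}(X)$-linear symmetric monoidal functor from that twist to $\mathbf B\otimes\mathrm{Dmod}(X)$. The category $\mathbf R$ is rigid and compactly generated, and it acts on $\mathcal C$ by Hecke functors. We write the action as $\star$. The natural functor

$$\mathrm{loc}:\mathbf R\to\mathrm{QC}(\mathrm{Loc})$$

has a continuous fully faithful right adjoint.

A finite-dimensional representation $V$ with a central character gives an object $\mathcal E_V$ of $\mathbf R\otimes\mathrm{Dmod}(X)$, twisted by a gerbe on $X$. For an oppositely twisted coherent D-module $E$ on $X$, the object

$$T_{V,E}=\Gamma_{\rm dR}(X,\mathcal E_V\otimes E)\in\mathbf R$$

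is compact.

By Tsen's theorem we may trivialize the underlying $\mathbb G_m$-gerbe and view $\mathcal E_V$ as an $\mathcal O_X$-module. Induced modules $E$ then give the objects $\Gamma(X,\mathcal E_V\otimes L)$, for line bundles $L$. Their tensor products generate $\mathbf R$.

Fix $x_0\in X$ and trivialize $\mathcal G_Z$ there. For any representation $W$, write $\mathcal E_{W,x_0}\in\mathbf R$ for the fiber at $x_0$.

### 2.3. Twisted local systems

**2.3.1.** The gerbe $\mathcal G_Z$ comes from a finite central subgroup $A_0$. So $\mathrm{Loc}$ is a fiber of the map from $H/A_0$-local systems to $A_0$-gerbes, and its basic properties follow from the untwisted ones. It is a quasi-compact derived algebraic stack.

Suppose $G$ is semisimple and $g\ge2$. Then $\mathrm{Loc}$ is classical [BD, Sect. 2.11]. It is the quotient by $H$ of the scheme of local systems framed at $x_0$. It has a good moduli space $\pi:\mathrm{Loc}\to\mathcal M$, whose closed points are the semisimple local systems [Sim94].

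The stack $S=\pi^{-1}(\mathcal M^{\rm irr})$ is smooth of dimension $2d$ and has finite diagonal. Its tangent complex at $\sigma$ is $\Gamma_{\rm dR}(X,\mathrm{ad}_\sigma)[1]$.

Irreducible local systems for a proper Levi $H'$ contribute a locus of dimension $(2g-2)\dim H'+2\dim Z_{H'}$ to $\mathcal M$. Since $\dim H-\dim H'\ge2\dim Z_{H'}$, we get

$$\dim(\mathcal M\setminus\mathcal M^{\rm irr})\le 2d-2.\tag{2.2}$$

We will also use that stacks of bundles are *very good* for semisimple groups and $g\ge2$. That is, bundles with an automorphism group of dimension $n>0$ have codimension greater than $n$ [BD, Prop. 2.1.2].

**Lemma 2.3.2.** *Under $(*)$, the stack $S$ is connected and simply connected.*

*Proof.* We follow [GR24] and may take $k=\mathbb C$. The stack of twisted $H$-bundles has the homotopy type of the space of sections of a fibration over a surface, with 3-connected fiber $BH$. So it is connected and simply connected. The same holds for its stable locus, whose complement has codimension at least two by $(*)$.

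The preimage $S'$ of the stable locus in $\mathrm{Loc}$ is a torsor under the cotangent bundle, and it lies in $S$. Connections on a bundle with an $n$-dimensional automorphism group form a space of dimension at most $d+n$. By very goodness, $S\setminus S'$ has dimension less than $2d$. So $S'$ is dense in the smooth stack $S$, and the lemma follows. ∎

### 2.4. Constant terms

**2.4.1.** Let $P$ be a parabolic with Levi quotient $M$. The parameter $q$ induces one for $M$, whose dual group is a Levi subgroup $H_M\subset H$. The gerbe on $\mathrm{Bun}_P$ descends to $\mathrm{Bun}_M$, so the functor $\mathrm{CT}=\mathfrak q_*\mathfrak p^!$ is defined. An object is *cuspidal* if it is killed by $\mathrm{CT}$ for all proper $P$.

We use two results of Drinfeld and Gaitsgory.

1. The category $\mathcal C$ is compactly generated [DG15]. Compact objects live on finitely many components and are coherent on every chart.
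2. There is an open $U\subset Y$, quasi-compact in each component and stable under central translations, such that every cuspidal object is the $*$-extension of its restriction to $U$ [DG16, Prop. 1.4.6].

Their proofs use only the unipotent and contracting geometry of deep Harder–Narasimhan strata. The gerbe descends from these strata to $\mathrm{Bun}_M$, so the proofs apply to $\mathcal C$.

**Lemma 2.4.2.** *Let $T=T_{V,E}$, and let $V|_{H_M}=\bigoplus_{i=1}^rV_i$ be a decomposition into irreducibles. There are twisted rank one local systems $\ell_i$, trivial when $V_i$ is trivial, with the following property. Put $T_i=T_{V_i,\ell_i\otimes E}$. Then $\mathrm{CT}\circ T^{\otimes n}$ has a finite $\Sigma_n$-equivariant filtration with associated graded $T_{(n)}\circ\mathrm{CT}$. Here*

$$T_{(n)}=\bigoplus_{n_1+\dots+n_r=n}\mathrm{Ind}_{\prod\Sigma_{n_i}}^{\Sigma_n}\Big(\bigotimes_iT_i^{\otimes n_i}\Big),$$

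*up to a shift and a twist by sign characters in each summand.*

*Proof.* The kernel of $T^{\otimes n}$ is $\mathcal S^{\circledast n}\otimes E^{\boxtimes n}$, where $\mathcal S^{\circledast n}$ is the external fusion power of the Satake sheaf of $V$. Up to the sign character, its equivariant structure extends the permutation structure on the locus of distinct points.

Pull the Hecke stack back to $\mathrm{Bun}_P$. A $P$-reduction of one bundle induces a $P$-reduction of the other. Stratify by the change in degree. The strata are $\Sigma_n$-stable, they are the components of the Hecke stack of $P$, and finitely many meet the support. By base change, the associated graded is $\mathrm{CT}$ followed by the $M$-Hecke functor with kernel $J(\mathcal S^{\circledast n})\otimes E^{\boxtimes n}$. Here $J$ is the local Jacquet functor.

Up to a shift on each component, $J$ preserves perverse sheaves that are universally locally acyclic over $X^n$. It corresponds to restriction to $H_M$, up to a rank one twist depending on the central character [GL18, Sects. 5 and 9], [Zha24]. Such sheaves, with their equivariant structures, are determined over the locus of distinct points. There $J(\mathcal S^{\circledast n})=J(\mathcal S)^{\boxtimes n}$, and decomposing $J(\mathcal S)$ gives the formula. ∎

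## 3. The de Rham spectral action

In this section we prove the vanishing conjecture of [GL18, Sect. 9.6]. Its untwisted case is [Gai15, Theorem 4.5.2].

**Theorem 3.0.1.** *The kernel of $\mathrm{loc}$ acts by zero on $\mathcal C$. Hence the Hecke action factors through $\mathrm{QC}(\mathrm{Loc})$.*

### 3.1. Schur finiteness

For a partition $\lambda$, let $\mathbb S_\lambda$ be the Schur functor and $d_\lambda$ the dimension of the corresponding representation of the symmetric group. We use two standard facts [Del02].

- For every $C$, some $\lambda$ has $d_\lambda>C^{|\lambda|}$.
- For every $\mu$ there is a $C$ such that $d_\lambda>C^{|\lambda|}$ implies $\lambda\supset\mu$. In that case $\mathbb S_\lambda T$ is a summand of $\mathbb S_\mu T\otimes T^{\otimes(|\lambda|-|\mu|)}$.

**Proposition 3.1.1.** *For $T=T_{V,E}$, some $\mathbb S_\lambda T$ acts by zero on $\mathcal C$.*

**Lemma 3.1.2.** *Twisted D-modules on a quasi-compact algebraic stack with affine diagonal have a single compact generator.*

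*Proof.* The twisted category is a direct factor of the D-modules on the total space of the gerbe. So we may ignore the twist.

By [DG13, Sect. 10.3], a nonempty open substack of the reduced stack has a finite étale cover which is a unipotent gerbe over $Z\times BK$. Here $Z$ is smooth and affine, and $K$ is connected and reductive. This cover has a compact generator, and hence so does the open substack.

The whole category is compactly generated [DG13], so some compact object restricts to a generator on the open substack. Add a generator for the closed complement, which exists by Noetherian induction. ∎

**3.1.3. Proof of Proposition 3.1.1: reduction to cuspidal objects.** We use induction on the semisimple rank.

Take a proper parabolic and use the notation of Lemma 2.4.2. By induction there is a $C$ such that $\mathbb S_\lambda T_i$ acts by zero whenever $d_\lambda>C^{|\lambda|}$. Induction from a Young subgroup multiplies dimensions by at most $r^n$. So the $\mu$-isotypic part of $T_{(n)}$ acts by zero if $d_\mu>(rC)^n$.

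Hence, for suitable $\mu$, the object $a_0=\mathbb S_\mu T$ sends all of $\mathcal C$ to cuspidal objects. So does $a_0^\vee$, which is a summand of $a_0\otimes a_0^\vee\otimes a_0^\vee$.

**3.1.4. One generator.** For a character $\nu$ of $H$, the object $t^\nu=\mathcal E_{\nu,x_0}$ acts by a central translation. These translations act freely on $\pi_0(Y)$, with finitely many orbits. Let $U_0$ be the intersection of $U$ with a set of representative components.

By Lemma 3.1.2, there is a compact $\mathcal F_0$, supported on these components, which restricts to a generator on $U_0$. A cuspidal object right orthogonal to all $t^\nu\star\mathcal F_0$ is zero.

Write $\langle\mathcal F\rangle$ for the thick subcategory generated by the $t^\nu\star\mathcal F$. We claim that

$$a_0\star\mathcal F\in\langle a_0\star\mathcal F_0\rangle\quad\text{for every compact }\mathcal F.\tag{3.1}$$

Suppose $\mathcal F'$ is right orthogonal to $\langle a_0\star\mathcal F_0\rangle$. Then the cuspidal object $a_0^\vee\star\mathcal F'$ vanishes, so $\mathcal F'$ is right orthogonal to $a_0\star\mathcal F$. Since all objects in (3.1) are compact, the claim follows.

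**3.1.5. Growth.** Fix a chart covering $U_0$. For a compact cuspidal $\mathcal F$, consider the characteristic varieties on this chart of all the modules $H^i(t^\nu\star\mathcal F)$. Only finitely many are nonempty, and all are empty only if $\mathcal F=0$.

Let $\dim\mathcal F$ be their largest dimension. Let $e_s(\mathcal F)$ be the total multiplicity of their $s$-dimensional components. On objects of dimension at most $s$, the integer $e_s$ is additive on direct sums, subadditive on triangles, and invariant under shifts and translations.

Let $a$ range over tensor products of Schur functors of $T$, and put $\mathcal F_a=a\star a_0\star\mathcal F_0$. Suppose that no $\mathcal F_a$ vanishes. Choose $a$ with $s=\dim\mathcal F_a$ minimal.

By (3.1) and the commutativity of $\mathbf R$, we have $T\star\mathcal F_a\in\langle\mathcal F_a\rangle$. Say it is a summand of an extension of $C$ shifted translates of $\mathcal F_a$. Then all $T^{\otimes n}\star\mathcal F_a$ have dimension at most $s$, and for $|\lambda|=n$,

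$$d_\lambda\cdot e_s(\mathbb S_\lambda T\star\mathcal F_a)\le e_s(T^{\otimes n}\star\mathcal F_a)\le C^ne_s(\mathcal F_a).$$

For a suitable $\lambda$ this forces $e_s(\mathbb S_\lambda T\star\mathcal F_a)=0$, contradicting minimality.

So some $\mathcal F_a$ vanishes. By (3.1), $a\otimes a_0$ acts by zero. It is a direct sum of Schur functors of $T$, which proves the proposition. ∎

### 3.2. From Schur finiteness to local systems

**3.2.1.** By a *tensor category* we mean a rigid, compactly generated symmetric monoidal DG category. Call it *Schur-finite* if it is generated by tensor products of compact objects, each killed by some Schur functor.

A *point* of a tensor category is a symmetric monoidal functor to $\Omega$-mod, where $\Omega$ is a commutative DG algebra with $H^*(\Omega)=K[u^{\pm1}]$. Here $K$ is a field and $\deg u=2$. Compare [BSY22].

For compact $W$, consider Deligne's algebra

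$$\Omega(W)=\mathrm{Sym}(W\oplus W^\vee)/(\mathrm{coev}-1).$$

After base change to $\Omega(W)$, the object $W$ has $\mathbf 1$ as a summand. The weight zero part of $\Omega(W)$ is $\operatorname{colim}_n\mathrm{Sym}^nW\otimes(\mathrm{Sym}^nW)^\vee$. Its unit is given at stage $n$ by the coevaluation of $\mathrm{Sym}^nW$. This has two consequences.

(i) If all $\mathrm{Sym}^nW$ are nonzero, then $\Omega(W)\neq0$, because $\mathbf 1$ is compact.

(ii) If the categorical dimension of $W$ is a positive integer, then all these coevaluations split. So base change to $\Omega(W)$ is conservative.

**Lemma 3.2.2.** *In a Schur-finite tensor category, a compact object that vanishes at every point is zero.*

*Proof.* Let $W\ne0$ be compact. It is a summand of $W\otimes W\otimes W^\vee$, so its tensor powers are nonzero. Hence either all its symmetric powers or all its exterior powers are nonzero. Apply (i) to $W$ or $W[1]$. Over a nonzero algebra, $W$ acquires a shift of $\mathbf 1$ as a summand, and it can no longer vanish at a point.

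Next apply the same step to a generator, then to the complementary summand, and so on. This terminates, because a given Schur functor kills only finitely many super vector spaces. Do this for all generators, by transfinite induction. The resulting algebra is nonzero by compactness of $\mathbf 1$, and its module category is generated by the unit.

We have reached the modules over a nonzero commutative DG algebra. Tensor it with $k[u^{\pm1}]$. Killing an odd class or a non-invertible even class keeps the algebra nonzero. Iterating gives a point. ∎

**Lemma 3.2.3.** *Let $\varphi:\mathbf R\to\mathbf B$ be a symmetric monoidal functor to a tensor category, and put $\Omega_0=\tau^{\le0}\mathrm{End}(\mathbf 1)$. Let $V$ run through a set of irreducible representations generating $\mathrm{Rep}(H)$. Suppose each $\varphi(\mathcal E_V)\in\mathbf B\otimes\mathrm{QC}(X)$ is free, locally on $\operatorname{Spec}\Omega_0\times X$. Then $\varphi$ factors through $\mathrm{loc}$.*

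*The hypothesis holds if $\varphi$ is a point.*

*Proof.* Work étale locally on $X$, where $\mathcal G_Z$ is trivial. Taking summands of tensor products, all $\varphi(\mathcal E_V)$ are locally free.

Apply the continuous right adjoint of $\Omega_0\text{-mod}\to\mathbf B$, and then $\tau^{\le0}$. This gives a lax monoidal functor $V\mapsto\mathcal E_V^0$ to $\Omega_0$-families of D-modules on $X$. By local freeness, $\mathcal E_V^0$ is a vector bundle, its base change to $\mathbf B$ is $\varphi(\mathcal E_V)$, and the lax structure is strict. The construction is canonical, so it glues to an $\Omega_0$-point of $\mathrm{Loc}$ inducing $\varphi$.

Now let $\varphi$ be a point. The cohomology sheaves of $\varphi(\mathcal E_V)$ are coherent on $X_K$ and carry twisted connections, so they are locally free. The odd ones vanish because $\wedge^{\dim V+1}\mathcal E_V=0$. ∎

**3.2.4. Proof of Theorem 3.0.1.** Let $\mathbf B$ be the quotient of $\mathbf R$ by the ideal generated by the compact objects that act by zero. The action factors through $\mathbf B$, and $\mathbf B$ is Schur-finite by Proposition 3.1.1. It suffices to find a jointly conservative family of functors out of $\mathbf B$ to which Lemma 3.2.3 applies. We treat a finite generating set of representations, one $V$ at a time.

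Let $r=\dim V$. Since $\mathrm{Loc}$ is quasi-compact, there is an $L$ such that $V_\sigma\otimes L$ and $V_\sigma^\vee\otimes L$ are globally generated and have no $H^1$, for every geometric point $\sigma$. We may also assume $H^1(L^2)=0$.

By Lemma 3.2.3, the object $W=\Gamma(X,\mathcal E_V\otimes L)$ is free of a fixed rank $n$ at every point of $\mathbf B$. Lemma 3.2.2 gives $\wedge^{n+1}W=0$. Hence $\prod_{i=0}^n(\dim W-i)=0$. So $\dim W$ is an integral combination of idempotents, and evaluation at points shows that it equals $n$.

Apply (ii) $n$ times. After a conservative base change, $W=\mathbf 1^n\oplus W'$. Then $W'=0$, since it is a summand of $\wedge^{n+1}W$. Do the same for the dual of $V$. Evaluation now gives maps

$$(L^{-1})^{\oplus n}\to\mathcal E_V\to L^{\oplus n'}.$$

Their composite is a matrix with entries in $H^0(\Omega_0)\otimes H^0(L^2)$. At every point of our tensor category, this matrix has rank $r$ along all of $X_K$.

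As $X$ is projective, the locus in $\operatorname{Spec}H^0(\Omega_0)$ where the rank falls below $r$ somewhere on $X$ is cut out by finitely many elements $f_i$. The compact object $\bigotimes_i\mathrm{cone}(f_i)$ vanishes at every point, so it is zero. The localizations at the $f_i$ are therefore jointly conservative.

After each localization, some $r\times r$ minor is locally invertible. So locally $\mathcal E_V=\mathbf 1^r\oplus\mathcal E'$. Finally $\mathcal E'=0$, because $\wedge^{r+1}\mathcal E_V=0$. ∎

## 4. Irreducible local systems and Hecke functors

From now on $G$ is semisimple and $g\ge2$. We show that $\mathcal C^{\rm irr}$ is cuspidal, and we realize skyscraper sheaves on $S$ inside finite Hecke functors.

**4.0.1. Notation.** For a geometric point $\sigma$ of $\mathrm{Loc}$, put $k_\sigma=\sigma_*\mathcal O$. Hecke eigensheaves with eigenvalue $\sigma\in\mathrm{Loc}(k)$ are the $k_\sigma$-modules in $\mathcal C$. For $\sigma\in S(k)$, the object $k_\sigma$ is perfect, with dual $k_\sigma[-2d]$.

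We regard $\mathcal O_S$ as an idempotent algebra in $\mathrm{QC}(\mathrm{Loc})$. Then $\mathcal O_S\star$ is left adjoint to the inclusion $\mathcal C^{\rm irr}\subset\mathcal C$.

On a Noetherian scheme, residue fields generate the derived category. Apply this to the scheme of framed local systems and use reductivity of $H$. It follows that $\mathcal O_S$ lies in the cocomplete subcategory generated by the $k_\sigma$, for geometric points $\sigma$ of $S$. The same holds for the local cohomology of $\mathcal O$ along a fiber of $\pi$, with $\sigma$ in that fiber.

For compact $\mathcal F$, the inner Hom $\mathcal Hom(\mathcal F,\mathcal F')\in\mathrm{QC}(\mathrm{Loc})$ has sections $\mathrm{Hom}(\mathcal F,\sigma_*\mathcal O_B\star\mathcal F')$ over an affine scheme $\sigma:B\to\mathrm{Loc}$. For $y\in Y(k)$, put $\delta_y=y_!k$. This object is compact and regular holonomic.

### 4.1. Cuspidality

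**Proposition 4.1.1.** *Every object of $\mathcal C^{\rm irr}$ is cuspidal.*

*Proof.* After extending $k$, it suffices to treat an eigensheaf $\mathcal F$ for $\sigma\in S(k)$.

The local system $\mathrm{ad}_\sigma$ is semisimple and has no invariants. Let $E_j$ be its distinct simple summands, and put $E=\bigoplus_j(E_j^\vee)^{\oplus\operatorname{rk}E_j}$.

Let $E'$ be any local system of rank $\dim H$. Both $h^0(E\otimes E')$ and $h^2(E\otimes E')$ are at most $\dim H$. Equality holds for $E'=\mathrm{ad}_\sigma$, and it fails if $E'$ has a trivial summand. The Euler characteristic does not depend on $E'$. So if $N=\dim H^*(E\otimes\mathrm{ad}_\sigma)$, then $\dim H^*(E\otimes E')\le N-1$ whenever $E'$ has a trivial summand.

Apply Lemma 2.4.2 to $T=T_{\mathfrak h,E}$. For a proper Levi, $\mathfrak h|_{H_M}$ contains the trivial representation. So the fibers of $T_{(n)}$ at $H_M$-local systems have dimension at most $(N-1)^n$.

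The fiber $T_\sigma^{\otimes n}$ has dimension $N^n$, while $\sum_{|\lambda|=n}\dim\mathbb S_\lambda T_\sigma$ grows polynomially in $n$. So some $\lambda$ has $\mathbb S_\lambda T_\sigma\ne0$ and $d_\lambda>(N-1)^{|\lambda|}$.

The $\lambda$-part of $T_{(n)}$ gives a perfect complex with zero fibers. It acts by zero, by Theorem 3.0.1 for $M$. Hence $\mathrm{CT}$ kills $\mathbb S_\lambda T\star\mathcal F=\mathbb S_\lambda T_\sigma\otimes\mathcal F$, and so it kills $\mathcal F$. ∎

### 4.2. Skyscrapers as direct summands

Let $\sigma:B\to S$ be a map from an affine scheme of finite type, with graph $\gamma:B\to B\times\mathrm{Loc}$. Put

$$T=\Gamma_{\rm dR}(X,\mathrm{ad}_\sigma^\vee\boxtimes\mathcal E_{\mathfrak h})\in\mathrm{Perf}(B\times\mathrm{Loc}).$$

**Proposition 4.2.1.** *Étale locally on $B$, there is a representation $W$ such that $\gamma_*\mathcal O_B[-2d]$ is a direct summand of $K=T^{\otimes2d}\otimes\mathcal E_{W,x_0}$.*

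*Proof.* Fix $b\in B(k)$. Near $b$, frame $\sigma$ at $x_0$ and trivialize $\sigma^*\det\mathbb T_S$. The map $\gamma$ is finite, and $\gamma^!=\gamma^*[-2d]$ on perfect complexes.

The group $\mathrm{Aut}(\sigma_b)\subset H$ is finite. Choose $W$, $w\in W$ and $w^*\in W^*$ such that $\langle w^*,sw\rangle$ is $1$ for $s=1$ and $0$ for all other $s\in\mathrm{Aut}(\sigma_b)$.

We have $\gamma^*T=\Gamma_{\rm dR}(X,\mathrm{End}(\mathrm{ad}_\sigma))$. It has the section $\mathrm{id}$. An equivariant retraction of $\mathfrak h\to\mathrm{End}(\mathfrak h)$ gives a map $p:\gamma^*T\to\sigma^*\mathbb T_S[-1]$. Define

$$v=\mathrm{id}^{\otimes2d}\otimes w:\mathcal O_B\to\gamma^*K,\qquad \phi=(\wedge\circ p^{\otimes2d})\otimes w^*:\gamma^*K\to\mathcal O_B[-2d].$$

By adjunction these give maps $\gamma_*\mathcal O_B[-2d]\to K\to\gamma_*\mathcal O_B[-2d]$. By Nakayama's lemma, it suffices to show that the composite is invertible over $b$.

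Over $b$ the composite lies in $\mathrm{End}^0(k_{\sigma_b})=k[\mathrm{Aut}(\sigma_b)]$. Let $\xi_1,\dots,\xi_{2d}$ be a basis of $H^1(X,\mathrm{ad}_{\sigma_b})$ of volume one. Tangent vectors act in degree one on the fiber of any perfect complex. Resolve the point by the Koszul complex of étale coordinates dual to the $\xi_i$. This shows that the coefficient of $s$ in the composite is

$$\pm\,\phi(\xi_1\cdots\xi_{2d}\cdot sv).$$

The $\xi_i$ act by cup product on $H^*(X,\mathrm{End}(\mathrm{ad}_{\sigma_b}))$, by derivations on tensor products, and by zero on $W$. So the coefficient vanishes for $s\neq1$. Also $p(\xi_i\cdot\mathrm{id})=\xi_i$, so the coefficient of $1$ is $\pm(2d)!$, which is nonzero. ∎

**Corollary 4.2.2.** *(a) For $y,y'\in Y(k)$, the complex $\mathcal Hom(\delta_y,\delta_{y'})$ is perfect on $S$.*

*(b) For $\sigma\in S(k)$, the functor $k_\sigma\star$ preserves regular holonomic complexes. If such a complex is locally a sum of shifted simple modules, then its image has semisimple cohomology. The same holds on $Y\times Y$, for the action in the first variable.*

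*Proof.* (a) Over $B$, this complex is a shifted summand of $\Gamma_{\rm dR}(X^{2d},\mathcal N\otimes(\mathrm{ad}_\sigma^\vee)^{\boxtimes2d})$. Here $\mathcal N$ is a holonomic complex independent of $B$, namely the stalk at $y$ of an iterated Hecke transform of $\delta_{y'}$.

The complex $\mathcal N$ lies in the thick subcategory generated by modules induced from vector bundles. For these we get the coherent cohomology of a $B$-family of vector bundles on $X^{2d}$, which is perfect.

(b) Take $B=\operatorname{Spec}k$. The functor $K\star$ forms a twisted external product with semisimple regular holonomic modules, and then a projective pushforward. Apply the decomposition theorem [Moc11]. Semisimplicity can be checked on charts. ∎

## 5. Semisimplicity

In this section we construct $\mathcal A$ and show that $\mathcal A$-mod is a direct factor of $\mathcal C^{\rm irr}$.

### 5.1. Nilpotent singular support

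**Theorem 5.1.1** ([NY19]; [AGK+20, Theorem 14.4.3 and Sect. 16]). *An object $\mathcal F\in\mathcal C$ has singular support in the global nilpotent cone if and only if every $\mathcal E_V\star\mathcal F$ is lisse along $X$.*

Here *lisse* means lying in $\mathcal C\otimes\mathrm{QLisse}(X)$, with the twist along $X$ understood.

The proofs are estimates of singular support on Hecke correspondences, and these are insensitive to a gerbe. For the forward implication, see [Par26]. The converse uses the Satake sheaf of one coweight, which must be central and regular for a certain Levi and must pair nontrivially with a given vector. Any positive multiple of this coweight serves equally well, and some multiple lies in $\Lambda^\sharp$. The twisted statement is also used in [Bog26].

The nilpotent cone is Lagrangian [Gin01]. So on a chart, the cohomology modules of such an $\mathcal F$ are unions of holonomic modules.

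For $\xi\in\mathcal M$, let $\Gamma_\xi\in\mathrm{QC}(\mathrm{Loc})$ be the pullback of the local cohomology of $\mathcal O_{\mathcal M,\xi}$. For a closed point $m$, put $\mathcal C_m=\Gamma_m\star\mathcal C$. The functor $\Gamma_m\star$ is right adjoint to the inclusion of $\mathcal C_m$.

**Corollary 5.1.2.** *The objects with nilpotent singular support form the category $\bigoplus_{m\in\mathcal M(k)}\mathcal C_m$. In particular, $\mathcal C_m$ is stable under truncations and subquotients.*

*Proof.* If a geometric point $\tau$ lies over a closed point, then $V_\tau$ is an extension of local systems defined over $k$. So the objects $k_\tau\star\mathcal F$ satisfy the criterion of Theorem 5.1.1, and hence so does all of $\mathcal C_m$.

Conversely, let $\mathcal F$ satisfy the criterion, and suppose $k_\tau\star\mathcal F\neq0$. Then $\mathrm{ad}_\tau$, viewed as a D-module over $k$, is a union of local systems. So its simple constituents are defined over $k$. The map from $\mathcal M$ to the moduli space of $\mathrm{GL}(\mathfrak h)$-local systems has finite fibers, so $\pi(\tau)$ is closed.

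Thus $\Gamma_\xi\star\mathcal F=0$ for all non-closed $\xi$. The filtration of $\mathcal O_{\mathcal M}$ by dimension of support gives $\mathcal F=\bigoplus_m\Gamma_m\star\mathcal F$. ∎

**5.1.3. Kernels.** Let $\mathcal C'$ be the category for $-q$. Then $\mathcal C\otimes\mathcal C'$ is a category of twisted D-modules on $Y\times Y$, and the twist is trivial on the diagonal. We let $\mathrm{QC}(\mathrm{Loc})$ act in the first variable.

An object lies in $\mathcal C_m\otimes\mathcal C'$ exactly when its sections over each chart of the second factor lie in $\mathcal C_m$. So this subcategory is stable under truncations.

Take a perverse object of $\mathcal C_m\otimes\mathcal C'$ on a product of charts. Its socle filtration in the first variable is exhaustive. The subquotients are sums of modules $\mathcal F\boxtimes\mathcal F'$ with $\mathcal F$ simple and holonomic.

**Lemma 5.1.4.** *Let $\sigma\in S(k)$ and $m=\pi(\sigma)$. On $\mathcal C_m$, each functor $H_W=\mathcal E_{W,x_0}\star$ is $t$-exact, and $k_\sigma\star$ has amplitude in $[-2d,0]$.*

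*Proof.* By Proposition 4.1.1, restriction to $U$ is conservative on $\mathcal C_m$. So perverse objects of $\mathcal C_m$ are unions of objects of finite length.

Choose $W_0$ containing every irreducible representation of $\mathrm{Aut}(\sigma)$. Near $\sigma$, every $\mathcal E_{W,x_0}$ is a summand of a sum of copies of $\mathcal E_{W_0,x_0}$. So the amplitude of $H_W$ on $\mathcal C_m$ is bounded independently of $W$.

For simple $\mathcal F$, the hard Lefschetz theorem [Moc11] shows that the set of degrees in which $H_W\mathcal F$ has cohomology is symmetric about zero. Let $e$ be the largest such degree, over all $W$ and all simple $\mathcal F\in\mathcal C_m$.

Choose a simple $\mathcal F'\subset H^{-e}(H_W\mathcal F)\ne0$. The adjoint map $H_{W^*}\mathcal F'[e]\to\mathcal F$ is nonzero, so $H^e(H_{W^*}\mathcal F')\neq0$. By symmetry $H^{-e}(H_{W^*}\mathcal F')\ne0$. This module embeds in $H^{-2e}(H_{W^*\otimes W}\mathcal F)$. Hence $2e\le e$, and $e=0$.

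Over an affine neighborhood of $m$, the sheaf $k_\sigma$ has a resolution of length $2d$ by summands of bundles $\mathcal E_{W,x_0}$. This gives the second assertion. ∎

### 5.2. The diagonal

Let $\Delta$ be the diagonal of $Y$. The next result is modeled on [Gai17] and [Che23].

**Proposition 5.2.1.** *The natural map $\Delta_!k\to\Delta_*k$ factors through a regular holonomic complex $\mathcal I$ which is locally a sum of shifted simple modules. Both arrows become isomorphisms after applying $\mathcal O_S\star$.*

**5.2.2. Drinfeld's compactification.** We recall the geometry from [Sch16] and [Che23].

Let $\mathrm{Vin}\to\mathbb A^I$ be the Vinberg semigroup, where $I$ is the set of simple roots. Let $\mathrm{VinBun}$ classify maps $X\to G\backslash\mathrm{Vin}/G$ which generically land in the nondegenerate locus. Let $\overline Y$ be its quotient by the maximal torus. The diagonal factors as

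$$Y\xrightarrow{\,r\,}Y\times BZ_G\xrightarrow{\,j\,}\overline Y\xrightarrow{\,\overline\Delta\,}Y\times Y,$$

with $r$ finite étale, $j$ open, and $\overline\Delta$ schematic and proper.

The boundary lies over the coordinate hyperplanes. It is stratified by a proper parabolic $P$ and by the degrees of the induced $P$- and $P^-$-reductions. Each stratum has the form $\mathrm{Bun}_P\times_{\mathrm{Bun}_M}\mathcal Z$, where $\mathrm{Bun}_P$ records the first bundle and $\mathcal Z$ records the second bundle and the remaining data.

These references take $G$ simply connected, but the facts just stated do not need this. In particular, properness follows from the valuative criterion for the wonderful compactification, applied at the generic point of $X$, since $\mathrm{Vin}$ is affine. We do not use density of $j$.

**5.2.3. Proof of Proposition 5.2.1.** Put $\mathcal L=r_*k$ and $\mathcal I=\overline\Delta_*j_{!*}\mathcal L$. The decomposition theorem gives the assertion about $\mathcal I$. Let $\mathcal K$ be the cone of either arrow in $j_!\mathcal L\to j_{!*}\mathcal L\to j_*\mathcal L$. We must show that $\mathcal O_S\star\overline\Delta_*\mathcal K=0$.

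We first show that the $*$-restriction of $\mathcal K$ to a boundary stratum is pulled back along the projection $\rho$ to $\mathcal Z$.

Let $\widetilde G\subset G\times G\times\mathbb A^I$ be the stabilizer of the standard section of $\mathrm{Vin}$. It is smooth over $\mathbb A^I$. Its fiber at an invertible $t$ is the graph of $\mathrm{Ad}_t$, and its fiber at the base point of the $P$-stratum is $P\times_MP^-$. For the maximal unipotent subgroup $N$, the formula $n\mapsto(n,\mathrm{Ad}_tn)$ extends to a homomorphism $N\times\mathbb A^I\to\widetilde G$. At the base point of the $P$-stratum, it sends $n\in N_P$ to $(n,1)$.

Fix $z\in X$. Over the open part of $\mathrm{VinBun}$ which is nondegenerate at $z$, consider the torsor of trivializations of the $\widetilde G$-bundle on the disc at $z$. The loop group $L_zN$ acts on it by regluing, over $\mathbb A^I$.

This group is a union of pro-unipotent groups. So the gerbe and the twisted local system $\mathcal L$ are canonically equivariant. The three extensions of $\mathcal L$ are then equivariant, and so is $\mathcal K$.

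On a $P$-stratum, $L_zN_P$ modifies only the $P$-bundle. Torsors for unipotent groups on $X\setminus z$ are trivial, so it acts transitively along the fibers of $\rho$, with unipotent stabilizers. This proves the claim, as these open parts cover $\mathrm{VinBun}$ when $z$ varies.

Thus $\mathcal K$ is built, by extensions and colimits, from objects $i_!\rho^*\mathcal K_0$, where $i$ is the inclusion of a stratum. For $\mathcal K'\in\mathcal C^{\rm irr}\otimes\mathcal C'$ we have

$$\mathrm{Hom}(\overline\Delta_!i_!\rho^*\mathcal K_0,\mathcal K')=\mathrm{Hom}(\mathcal K_0,\rho_*i^!\overline\Delta^!\mathcal K').$$

By base change, the last argument is a pullback of $(\mathrm{CT}\otimes\mathrm{id})\mathcal K'$. This vanishes by Proposition 4.1.1. ∎

### 5.3. The algebra $\mathcal A$

Let $Y^\circ\subset Y$ be the dense open substack of stable bundles with automorphism group $Z_G$ and no nonzero nilpotent Higgs field. On $Y^\circ$, the cohomology modules of an object with nilpotent singular support are unions of local systems.

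Choose one point $x$ in each component of $Y^\circ$, and put

$$\delta=\bigoplus_x\delta_x,\qquad\mathcal A=\mathcal Hom(\delta,\delta)|_S.$$

We use right $\mathcal A$-modules.

**Lemma 5.3.1.** *For $\sigma\in S(k)$, we have $k_\sigma\star x_!k\simeq k_\sigma\star x_*k$. This complex is a semisimple regular holonomic module of finite length, placed in degree $-d$.*

*Proof.* By Proposition 5.2.1,

$$\mathcal K_\sigma:=k_\sigma\star\Delta_!k\simeq k_\sigma\star\mathcal I\simeq k_\sigma\star\Delta_*k.$$

By Corollary 4.2.2, its cohomology modules are semisimple. By Sect. 5.1.3, they are locally sums of external products.

Inversion on the Hecke stack identifies a Hecke transform of $\Delta_*k$ in the second variable with one in the first. So the Hecke transforms of $\mathcal K_\sigma$ in the second variable are lisse along $X$. By Theorem 5.1.1 for $-q$, the complex $\mathcal K_\sigma$ is lisse near $x$ in the second variable.

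Its $*$- and $!$-restrictions to $Y\times x$ therefore agree up to the shift $[2d]$, and they have semisimple cohomology. Since $k_\sigma$ is dualizable, $k_\sigma\star$ commutes with both restrictions. Base change gives $k_\sigma\star x_!k\simeq k_\sigma\star x_*k$. Call this complex $\mathcal P$.

For a holonomic complex $\mathcal F$,

$$\mathrm{Hom}(\mathcal P,\mathcal F)=x^!(k_\sigma[-2d]\star\mathcal F),\qquad \mathrm{Hom}(\mathcal F,\mathcal P)=\big(x^*(k_\sigma[-2d]\star\mathcal F)\big)^*.\tag{5.1}$$

Let $\mathcal F\in\mathcal C_{\pi(\sigma)}$ be perverse. By Lemma 5.1.4, $k_\sigma[-2d]\star\mathcal F$ lies in degrees $[0,2d]$, and it is lisse near $x$. So the first complex in (5.1) lies in degrees $\ge d$, and the second in degrees $\ge-d$.

Taking for $\mathcal F$ the top and the bottom cohomology of $\mathcal P$ shows that $\mathcal P$ lies in degree $-d$. Finite length follows by restriction to $U$. ∎

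**Proposition 5.3.2.** *The algebra $\mathcal A$ is a vector bundle with semisimple fibers. There is a $\mathrm{QC}(S)$-linear decomposition*

$$\mathcal C^{\rm irr}\simeq\mathcal A\text{-mod}\times\mathcal C_2,$$

*and the objects of $\mathcal C_2$ vanish on $Y^\circ$.*

*Proof.* By Corollary 4.2.2, $\mathcal A$ is perfect. By Lemma 5.3.1, its fiber $\mathcal A_\sigma=\bigoplus_xx^!(k_\sigma\star\delta)$ lies in degree zero. So $\mathcal A$ is a vector bundle.

The functor $-\otimes_{\mathcal A}\delta$ embeds $\mathcal A$-mod fully faithfully in $\mathcal C^{\rm irr}$. It sends $\sigma_*\mathcal A_\sigma$ to $k_\sigma\star\delta$. Hence

$$\mathcal A_\sigma\rtimes\mathrm{Aut}(\sigma)\simeq\mathrm{End}^0(k_\sigma\star\delta).$$

The right side is semisimple by Lemma 5.3.1. The radical of $\mathcal A_\sigma$ generates a nilpotent ideal in it, so this radical is zero. Thus $\mathcal A$ is a separable algebra.

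Let $\mathcal C_2$ be the right orthogonal of $\mathcal A$-mod. Take $\mathcal F\in\mathcal C_2$ and a geometric point $\tau$ of $S$. The object $k_\tau\star\mathcal F$ has nilpotent singular support over the field of definition of $\tau$, and its stalks at the points $x$ vanish. So it vanishes on $Y^\circ$. By Sect. 4.0.1, so does $\mathcal F$.

The objects $\delta_y$, for $y\in Y(k)$, generate $\mathcal C^{\rm irr}$ over $\mathrm{QC}(S)$. To see this, suppose $k_\tau\star\mathcal F\neq0$, and consider a maximal irreducible component of its support on a chart. The nilpotent cone is defined over $k$. So this component is defined over $k$, and the cohomology modules are lisse along a dense open subset of it defined over $k$. A $k$-point of that subset has nonzero stalk.

It follows that $\mathcal C_2$ is generated by the objects

$$\mathcal F_y=\mathrm{cone}\big(\mathcal Hom(\delta,\delta_y)\otimes_{\mathcal A}\delta\to\delta_y\big).$$

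By separability, the source of this map is a summand of $\mathcal Hom(\delta,\delta_y)\otimes_{\mathcal O_S}\delta$. Corollary 4.2.2 then shows that $\mathcal F_y$ is compact in $\mathcal C^{\rm irr}$ and that $\mathcal Hom(\mathcal F_y,\delta)$ is perfect.

By the isomorphism in Lemma 5.3.1, the fiber of $\mathcal Hom(\mathcal F_y,\delta)$ at $\sigma\in S(k)$ is dual to a shift of $\bigoplus_xx^*(k_\sigma\star\mathcal F_y)$. This is zero. So $\mathcal Hom(\mathcal F_y,\delta)=0$, and the two subcategories are orthogonal in both directions. ∎

## 6. Multiplicity one

It remains to show that $\mathcal C_2=0$ and to find the center of $\mathcal A$. Both follow from a bound on the number of direct factors of $\mathcal C^{\rm irr}$.

### 6.1. A Hartogs theorem

For an open $Y'\subset Y$ and $\mathcal V\in\mathrm{QC}(\mathrm{Loc})$, put

$$\Phi_{Y'}(\mathcal V)=\Gamma_{\rm dR}\big(Y',\Delta^!(\mathcal V\star\Delta_*\omega)\big).$$

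**Proposition 6.1.1.** *The map $H^{-2d}\Phi_{Y'}(\mathcal O)\to H^{-2d}\Phi_{Y'}(\mathcal O_S)$ is an isomorphism.*

The complex $\Phi_{Y'}(\mathcal V)$ is the limit, over charts $v:V\to Y'$, of

$$\Phi_v(\mathcal V)=\Gamma_{\rm dR}\big(V,v^*\Delta^!(\mathcal V\star\Delta_*\omega)\big).$$

Each $\Phi_v$ is continuous. We estimate it first at closed points of $\mathcal M$, and then at all points.

**Lemma 6.1.2.** *For every $m\in\mathcal M(k)$, the complex $\Phi_v(\Gamma_m)$ lies in degrees $\ge0$.*

*Proof.* Let $\mathcal F$ and $\mathcal F'$ be D-modules on $V$, with $\mathcal F$ holonomic. The complexes

$$\Gamma_{\rm dR}(V,\Delta_V^!(\mathcal F\boxtimes\mathcal F'))=\mathrm{Hom}(\mathbb D\mathcal F,\mathcal F'),\qquad \mathrm{Hom}(\mathcal F\boxtimes\mathcal F',\Delta_{V*}\omega)=\mathrm{Hom}(\mathcal F',\mathbb D\mathcal F)$$

lie in degrees $\ge0$.

If $v$ has relative dimension $n$, then the functor $(v\times v)^![-2n]=(v\times v)^*[2n]$ is $t$-exact. Writing $\mathcal K_V$ for its value on $\mathcal K$, we have

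$$v^*\Delta^!\mathcal K=\Delta_V^!\mathcal K_V,\qquad \mathrm{Hom}(\mathcal K,\Delta_*v_*v^*\omega)=\mathrm{Hom}(\mathcal K_V,\Delta_{V*}\omega).$$

Combine these with the filtration of Sect. 5.1.3. For the second formula, also use Čech resolutions of $\omega$ on quasi-compact opens. For $\mathcal K\in\mathcal C_m\otimes\mathcal C'$ we obtain:

(i) if $\mathcal K$ lies in degrees $\ge0$, then so does $\Gamma_{\rm dR}(V,v^*\Delta^!\mathcal K)$;

(ii) if $\mathcal K$ lies in degrees $<0$, then $\mathrm{Hom}^0(\mathcal K,\Delta_*\omega)=0$.

Now take $\mathcal K=\Gamma_m\star\Delta_*\omega$. By adjunction and (ii),

$$\mathrm{Hom}^0(\tau^{<0}\mathcal K,\mathcal K)=\mathrm{Hom}^0(\tau^{<0}\mathcal K,\Delta_*\omega)=0.$$

So $\mathcal K$ lies in degrees $\ge0$, and (i) applies. ∎

**6.1.3. Proof of Proposition 6.1.1.** Let $\xi\in\mathcal M$ have closure of dimension $s$. Choose $t_1,\dots,t_s\in\mathcal O_{\mathcal M,\xi}$ lifting a transcendence basis of the residue field. Let $k'$ be an algebraic closure of $k(t'_1,\dots,t'_s)$.

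The equations $t_i=t_i'$ cut out finitely many closed points $m$ of $\mathcal M_{k'}$ lying over $\xi$. We have

$$\Gamma_\xi\otimes_{k(t)}k'\simeq\bigoplus_m\mathrm{Kos}(t_1-t_1',\dots,t_s-t_s';\,\Gamma_m).$$

The object $\Gamma_\xi$ is a summand of the left side, and the Koszul complex occupies degrees $[-s,0]$. Lemma 6.1.2 over $k'$ shows that $\Phi_v(\Gamma_\xi)$ lies in degrees $\ge-s$.

The fiber of $\mathcal O\to\mathcal O_S$ has a finite filtration whose subquotients are sums of the $\Gamma_\xi$ with $\xi\notin\mathcal M^{\rm irr}$. By (2.2), $\Phi_v$ sends this fiber to degrees $\ge-2d+2$. The same then holds for the limit $\Phi_{Y'}$. The long exact sequence finishes the proof. ∎

### 6.2. The count

Put $\mathfrak Z=\mathrm{End}^0(\mathcal O_S\star\Delta_*k)$.

**Proposition 6.2.1.** *We have $1\le\dim\mathfrak Z\le|\pi_1(G)|\cdot|Z_G|$. An element of $\mathfrak Z$ that vanishes on $Y^\circ\times Y^\circ$ is zero.*

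*Proof.* By Propositions 5.2.1 and 6.1.1,

$$\mathfrak Z=\mathrm{Hom}^0(\Delta_!k,\mathcal O_S\star\Delta_*k)=H^{-2d}\Phi_Y(\mathcal O_S)=H^{-2d}\Phi_Y(\mathcal O).$$

By base change, the last group is the Borel–Moore homology in degree $2d$ of the inertia stack of $Y$. The coefficients are a rank one local system, trivial along the unit section.

Over $Y^\circ$ the inertia stack is $Y^\circ\times Z_G$. This is smooth of dimension $d$ and has $|\pi_1(G)|\cdot|Z_G|$ components. Its complement has dimension less than $d$, by very goodness. The bounds follow.

It also follows that restriction to $Y^\circ$ is injective on $H^{-2d}\Phi_Y(\mathcal O)$. Proposition 6.1.1 for $Y'=Y^\circ$ gives the last assertion. ∎

**6.2.2. Direct factors.** The projector onto a direct factor of $\mathcal C^{\rm irr}$ acts on $\mathcal C^{\rm irr}\otimes\mathcal C'$. So it defines an idempotent of $\mathfrak Z$.

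This idempotent is nonzero if the factor is nonzero. Indeed, the restriction of $\mathcal O_S\star\Delta_*\omega$ to $Y\times U$ is the kernel of $*$-extension from $U$ followed by $\mathcal O_S\star$. That functor is essentially surjective onto $\mathcal C^{\rm irr}$, by Proposition 4.1.1.

Hence $\mathcal C^{\rm irr}$ is nonzero, and it is a product of at most $|\pi_1(G)|\cdot|Z_G|$ nonzero categories.

### 6.3. Proof of Theorem 1.0.1

**6.3.1. Part (a).** The idempotent attached to $\mathcal C_2$ vanishes on $Y^\circ\times Y^\circ$, by Proposition 5.3.2. It is therefore zero, by Proposition 6.2.1. So $\mathcal C_2=0$. ∎

**6.3.2. Part (b).** The center of the separable algebra $\mathcal A$ is finite étale over $S$. By Lemma 2.3.2, $\mathcal A=\mathcal A_1\times\dots\times\mathcal A_N$, where each $\mathcal A_i$ is Azumaya of positive rank. We have $N\ge1$, since $\mathcal C^{\rm irr}\ne0$.

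We claim that each category $\mathcal A_i$-mod is a product of $|Z_H|$ nonzero categories. Given this, Sect. 6.2.2 and (2.1) yield $N|Z_H|\le|Z_H|$. So $N=1$.

*Suppose $Z_H$ is cyclic*, of order $n$ and with generator $z$. Then $z$ acts on every object of $\mathrm{QC}(S)$, compatibly with tensor products. On $\mathcal A_i$ it is locally conjugation by a unit $u$ with $u^n=1$. The choices of $u$ form a $\mu_n$-torsor on $S$, which is trivial. Fix a global $u$.

Now $u^{-1}z$ is an automorphism of the identity functor of $\mathcal A_i$-mod, of order dividing $n$. Tensoring with $\mathcal E_{V,x_0}$ multiplies its eigenvalue by the value at $z$ of the central character of $V$. So all $n$ eigencategories are nonzero.

*Suppose $G$ is adjoint.* Let $\lambda=\sum a_j\alpha_j$ lie in both $\Lambda^\sharp$ and the coroot lattice. Pairing with the fundamental coweights gives $a_jQ(\alpha_j)=0$. So $\lambda$ lies in the root lattice of $H$. The map from the characters of $Z_H$ to $\pi_1(G)=\pi_0(Y)$ is therefore injective, and it is bijective by (2.1).

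The functors $\mathcal E_{V,x_0}\star$ are conservative and preserve $\mathcal A_i$-mod. They shift the components of $Y$ by the central character of $V$. So $\mathcal A_i$-mod has a nonzero factor on each of the $|Z_H|$ components. ∎

**6.3.3. Proof of Corollary 1.0.2.** The category of eigensheaves for $\sigma$ is $\mathcal A_\sigma$-mod, and $\mathcal A_\sigma$ is a nonzero matrix algebra. The free module corresponds to $k_\sigma\star\delta$. So the generator $\mathcal F_\sigma$ can be taken to be a summand of $k_\sigma\star\delta[-d]$. Its properties follow from Lemma 5.3.1, Proposition 4.1.1 and Corollary 5.1.2.

For $k=\mathbb C$, the Riemann–Hilbert correspondence commutes with all Hecke functors and preserves singular support. It identifies constructible Betti eigensheaves with regular holonomic ones. This gives the last assertion. ∎
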